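\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ht}{\widetilde H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\dO}{{\partial\Omega}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Boundary control for fractional Laplacians]{Billiard rays, the trace $u/d^s$, and boundary control for fractional Laplacians of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

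\begin{abstract}
We determine the high frequency behavior of the boundary trace $u/d^s$ for the Dirichlet fractional Laplacian of any order $s>0$ in a bounded smooth domain. After normalization, $|u/d^s|^2$ converges to the pressure exerted on the boundary by a superposition of billiard rays.

We deduce the boundary observability theorem of Bardos, Lebeau and Rauch for the fractional wave equation with $s>1$, and its counterparts for the Schr\"odinger equation with $s\ge1/2$ and the heat equation with $s>1/2$. The estimates hold up to finitely many eigenfunctions. In a generic domain there are no such exceptions, and the spectrum is simple.
\end{abstract}

\maketitle

\section{Introduction and results}

We consider the wave equation
\begin{equation}\label{wave}
\left\{\begin{array}{rcll}
u_{tt}+(-\Delta)^su&=&0&\text{in }(0,T)\times\Omega\\
u&=&0&\text{in }(0,T)\times(\R^n\setminus\Omega),
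\end{array}\right.
\end{equation}
together with the Schr\"odinger and heat equations for the same operator. Throughout, $n\ge2$, $\Omega\subset\R^n$ is bounded, connected and smooth, and $(-\Delta)^s$, $s>0$, is the Fourier multiplier with symbol $|\xi|^{2s}$.

Solutions vanish on $\dO$ like $d^s$, where $d$ is the distance to the boundary, and $u/d^s$ plays the role of the normal derivative. We ask from which parts $\Sigma\subset\dO$ this quotient controls the energy of $u$. By duality, this is the problem of boundary controllability.

For $s=1$ there are two classical answers. The multiplier method \cite{Lions} is based on the Pohozaev identity, and applies when $\Sigma$ contains the part of $\dO$ where $x-x_0$ points outward, for some $x_0$. The theorem of Bardos, Lebeau and Rauch \cite{BLR} only requires that every ray of geometric optics hit $\Sigma$, and this condition is essentially necessary \cite{BG}.

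Ros-Oton and Serra found the fractional Pohozaev identity in \cite{RS1} for $s<1$, and in \cite{RS2} for $s>1$; see also \cite{G16}. Equation \eqref{wave} is one of the stated motivations of \cite{RS2}. The identity has since been used in the multiplier method for $s<1$. Biccari \cite{Bic} treated the Schr\"odinger equation. Biccari, Warma and Zuazua \cite{BWZ} observed waves with finitely many modes, and deduced null controllability of the heat equation for $1/2<s<1$. Both works are restricted to the multiplier geometry. On the microlocal side, Ivrii \cite{Ivr} studied the transversal reflection of singularities in order to obtain a two-term Weyl law.

The aim of this paper is to establish the theory of boundary control by rays for every order $s$. This requires treating all rays, including those which graze the boundary or glide along it, and identifying what each of them contributes to $u/d^s$.

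We first fix notation and recall results of Grubb. Let $d\in C^\infty(\R^n)$ be positive in $\Omega$, negative outside $\overline\Omega$, and equal to the signed distance near $\dO$, with $|\nabla d|\le1$. We set $N=\nabla d$, which on $\dO$ is the \emph{inner} unit normal. Let $\Ht^\rho$ be the space of elements of $H^\rho(\R^n)$ supported in $\overline\Omega$. Its dual is the space of restrictions $H^{-\rho}(\Omega)$. Functions on $\Omega$ are extended by zero. We write
\[
Au=\big((-\Delta)^su\big)\big|_\Omega,\qquad \gamma u=\Gamma(1+s)\,\frac{u}{d^s}\Big|_{\dO}.
\]
Fix $0<\epsilon<\min\{s,1/2\}$, let $\sigma=\frac12-s+\epsilon$, and let $\cD$ be the space of $u\in\Ht^s$ with $Au\in H^\sigma(\Omega)$, normed by $\|Au\|_{H^\sigma(\Omega)}$.

\begin{thm}[\cite{G15}]\label{grubb}
Let $s>0$.
\begin{itemize}
\item[(i)] $A:\Ht^\rho\to H^{\rho-2s}(\Omega)$ is an isomorphism for $s\le\rho<s+\frac12$, and $A$ maps $d^sC^\infty(\overline\Omega)$ onto $C^\infty(\overline\Omega)$.
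\item[(ii)] $\cD\subset d^sH^{1/2+\epsilon}(\Omega)+\Ht^{s+1/2+\epsilon}$, and $\gamma$ extends from $d^sC^\infty(\overline\Omega)$ to a bounded map $\cD\to L^2(\dO)$.
\end{itemize}
\end{thm}

As an operator in $L^2(\Omega)$ with form domain $\Ht^s$, $A$ is positive and self-adjoint. It has an orthonormal basis of real eigenfunctions, $A\phi_j=\lambda_j\phi_j$, which belong to $\cD$ by iterating (i). Let
\[
\Lambda=A^{1/(2s)},\qquad \kappa_j=\lambda_j^{1/(2s)},\qquad W(\kappa,R)=\operatorname{span}\{\phi_j:\ |\kappa_j-\kappa|\le R\},
\]
and let $\cF$ be the space of all finite linear combinations of eigenfunctions.

\begin{defi}\label{ray}
A \emph{ray} on a compact interval $I$ is a Lipschitz curve $x:I\to\overline\Omega$ such that
\[
|\dot x|=1\quad\text{a.e.},\qquad \ddot x=N(x)\,m_x\quad\text{in the interior of }I,
\]
where $m_x$ is a finite nonnegative measure on the interior of $I$, concentrated on $\{t:x(t)\in\dO\}$. We call $m_x$ the \emph{impulse} of the ray.

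An open set $\Sigma\subset\dO$ satisfies the \emph{geometric control condition} in time $T_0$ if $m_x(\{t:x(t)\in\Sigma\})>0$ for every ray on $[0,T_0]$.
\end{defi}

These are the generalized geodesics of Melrose and Sj\"ostrand \cite{MS}, written as solutions of the elastic bounce problem \cite{Sch}. A reflection at angle $\vartheta$ with the normal gives an atom of mass $2\cos\vartheta$. On a gliding arc, the density of $m_x$ is the curvature of the arc. A ray which receives no impulse from $\Sigma$ is straight near each of its visits to $\Sigma$. Thus our condition holds if every ray meets $\Sigma$ at a nondiffractive point, as required in \cite{BLR}. The proofs use only Definition \ref{ray}.

Our first result identifies the square of the trace with the impulse.

\begin{thm}\label{pressure}
Let $s>0$ and let $I$ be a compact interval. Let $h\to0$ along a sequence, $R_h=o(h^{-1/2})$, and
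\[
u_h(t)=e^{-it\Lambda}u_h^0,\qquad u_h^0\in W(1/h,R_h),\qquad \|u_h^0\|_{L^2}=1.
\]
Then there are a subsequence and a probability measure $\Pi$ on the set of rays on $I$ such that
\begin{align*}
\int_I\int_\Omega\psi\,|u_h|^2&\longrightarrow\iint_I\psi(t,x(t))\,dt\,d\Pi(x),\\
h^{2s}\int_I\int_\dO\psi\,|\gamma u_h|^2&\longrightarrow 2s\iint_I\psi(t,x(t))\,dm_x(t)\,d\Pi(x)
\end{align*}
for every continuous $\psi(t,x)$ that vanishes for $t$ near the endpoints of $I$.
\end{thm}

The order of the operator enters the limit only through the factor $2s$. For an eigenfunction, the Pohozaev identity reads
\begin{equation}\label{poho}
-\int_\dO|\gamma\phi|^2\,(x-x_0)\cdot N=2s\lambda\|\phi\|_{L^2}^2.
\end{equation}
It gives one moment of $|\gamma\phi|^2$, while Theorem \ref{pressure} describes the whole limit measure.

We now state the main theorem. Let $\cN_\Sigma$ be the span of the eigenfunctions $\phi$ of $A$ with $\gamma\phi=0$ on $\Sigma$.

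\begin{thm}\label{main}
Let $s>0$, and let $\Sigma$ satisfy the geometric control condition in time $T_0$. Then $\cN_\Sigma$ is finite dimensional. Moreover, the following estimates hold for all initial data in $\cF$ orthogonal to $\cN_\Sigma$, with constants depending only on $s,\Omega,\Sigma,T$.
\begin{itemize}
\item[(a)] If $s>1$ and $T>0$, the solutions of \eqref{wave} satisfy
\[
\int_0^T\!\!\int_\Sigma|\gamma u|^2\asymp\|u(0)\|^2_{H^s}+\|u_t(0)\|^2_{L^2}.
\]
\item[(b)] If $s>1/2$ and $T>0$, or if $s=1/2$ and $T\ge T_0$, the solutions of $iu_t=Au$ satisfy
\[
\int_0^T\!\!\int_\Sigma|\gamma u|^2\asymp\|u(0)\|^2_{H^s}.
\]
\item[(c)] If $s>1/2$ and $T>0$, the solutions of $u_t+Au=0$ satisfy
\[
\|u(T)\|^2_{L^2}\le C\int_0^T\!\!\int_\Sigma|\gamma u|^2.
\]
\end{itemize}
\end{thm}

The upper bounds in (a) and (b) need no hypothesis on $\Sigma$ or orthogonality of the data, so these estimates extend by density to finite energy solutions. To our knowledge, for noninteger $s$ none of the three statements was known outside the multiplier geometry. Part (c) extends the main theorem of \cite{BWZ} both in the geometry and in the range of $s$.

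The thresholds $s=1$ in (a) and $s=1/2$ in (b) cannot be lowered, and at $s=1/2$ the geometric condition is essentially necessary.

\begin{prop}\label{sharp}
\emph{(i)} The lower bound in {\rm(a)} fails if $s<1$, and the one in {\rm(b)} fails if $s<1/2$, for every $T$ and even for $\Sigma=\dO$.

\emph{(ii)} Let $s=1/2$, and let $I$ contain $[0,T]$ in its interior. Suppose that a ray $x$ on $I$ has $x(0)\in\Omega$, is the only ray on $I$ with its position and velocity at $t=0$, and receives no impulse from $\overline\Sigma$. Then the lower bound in {\rm(b)} fails for data of arbitrarily high frequency.
\end{prop}

The uniqueness assumed in (ii) is automatic when $\dO$ has no contact of infinite order with its tangent lines \cite{MS}.

It remains to study $\cN_\Sigma$. By \eqref{poho}, $\cN_\dO=\{0\}$; this is the unique continuation property of \cite[Corollary 1.8]{RS2}. For generic domains we can replace $\dO$ by any nonempty open subset. Fix an open ball $B_0\supset\overline\Omega$. Let $\cO$ be the set of smooth maps $\Phi:\R^n\to\R^n$ which equal the identity outside $B_0$ and satisfy $\sup|D\Phi-\mathrm{Id}|<1$. With the $C^\infty$ topology, it is a Baire space of diffeomorphisms.

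\begin{thm}\label{generic}
Let $s>0$. For $\Phi$ in a residual subset of $\cO$, all Dirichlet eigenvalues of $(-\Delta)^s$ in $\Phi(\Omega)$ are simple, and no eigenfunction has a trace that vanishes on a nonempty open subset of the boundary.
\end{thm}

Generic simplicity is proposed in \cite{RS2} as an application of unique continuation. It was proved for $s=1$ in \cite{Mic}, for $s=2$ in \cite{OZ}, and for $s<1$ in \cite{FGMP}. We follow the same scheme for that part of the theorem.

\begin{cor}\label{exact}
The estimates of Theorem \ref{main} hold for all data in $\cF$ in each of the following cases.
\begin{itemize}
\item[(i)] The domain is generic in the sense of Theorem \ref{generic}, and $\Sigma$ is any set satisfying the geometric control condition in time $T_0$.
\item[(ii)] The domain is arbitrary, $\Sigma\supset\{x\in\dO:(x-x_0)\cdot N<0\}$ for some $x_0\in\R^n$, and $T_0>2\max_{\overline\Omega}|x-x_0|$.
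\end{itemize}
\end{cor}

\begin{rem}
Consider the same equations with the nonhomogeneous condition $y/d^{s-1}=f\chi_\Sigma$ on $\dO$, understood by transposition; see \cite[Remark 1.9]{RS2} and \cite{BWZ}. By the usual duality \cite{Lions}, in the cases of Corollary \ref{exact} controls $f\in L^2((0,T)\times\Sigma)$ give exact controllability of waves in $L^2\times H^{-s}$, exact controllability of the Schr\"odinger equation in $H^{-s}$, and null controllability of the heat equation. We do not claim that $\cN_\Sigma=\{0\}$ in every domain, nor that the geometric condition is necessary above the thresholds.
\end{rem}

Section \ref{s2} explains the method and states the auxiliary results, most of which are proved in Section \ref{s3}. Section \ref{s4} contains the proof of Theorem \ref{pressure}. Theorem \ref{main} and Proposition \ref{sharp} are proved in Sections \ref{s5} and \ref{s6}, and Theorem \ref{generic} and Corollary \ref{exact} in Section \ref{s7}. The Appendix deals with Lemma \ref{super}.

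\section{Ingredients of the proof}\label{s2}

For $s=1$, G\'erard and Leichtnam \cite{GL} derived a transport equation for semiclassical measures by using multipliers of any order in the tangential directions and of order one in the normal direction. We show that such multipliers can also be used for $(-\Delta)^s$. The starting point is the formula
\begin{equation}\label{ibp}
(Au,\partial_iv)+(\partial_iu,Av)=\int_\dO\gamma u\,\overline{\gamma v}\,N_i,\qquad u,v\in d^sC^\infty(\overline\Omega).
\end{equation}
This is \cite[Theorem 1.5]{RS2} for $s>1$. For $s<1$ it is proved in \cite{RS1}, with the sign corrected in \cite{RS2}, and for $s=1$ it is classical. Here $(\cdot,\cdot)$ denotes the $L^2$ product, linear in the first entry, and its extension to dual Sobolev spaces. We write $\|\cdot\|$ and $\|\cdot\|_\rho$ for the norms of $L^2$ and $H^\rho(\R^n)$.

Let $\Psi^m$ be the classical pseudodifferential operators of order $m$ on $\R^n$, regarded as maps $H^\rho_{\rm comp}\to H^{\rho-m}_{\rm loc}$. Then $L=(-\Delta)^s\in\Psi^{2s}$, because its low frequency part has a smooth kernel.

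We call a smooth real vector field $Y$ \emph{tangential} if $Y\cdot N=0$ in a neighborhood of $\dO$. Let $\cT^k$ consist of sums of products of at most $k$ tangential fields, with smooth complex coefficients. Every $B\in\cT^k$ restricts to a differential operator $B_\partial$ on $\dO$, and every differential operator on $\dO$ arises in this way. We write $\Psi^m\cT^k$ for finite sums of products. Clearly
\begin{equation}\label{incl}
\cT^k\Psi^m\subset\Psi^m\cT^k,\qquad\text{and}\qquad \Psi^m\cT^k\subset\Psi^{m+1}\cT^{k-1}\quad\text{if }k\ge1.
\end{equation}

The difficulty is that only $s+\frac12$ normal derivatives are available, and not even all of them. The following gain of one normal derivative is what makes the method work. Tangential commutators and the normal dilation field also appear in \cite{Ivr}.

\begin{lem}\label{comm}
If $B\in\cT^k$, then $[L,B]\in\Psi^{2s-1}\cT^k$.
\end{lem}

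From now on we fix $r$ with $\max\{s,\frac12\}<r<s+\frac12$. Note that $\cD\subset\Ht^r$ and $\sigma\le\min\{r,r-2s+1\}$. For $0<h\le1$, let $E_h$ be the span of the $\phi_j$ with $\frac12\le h\kappa_j\le2$.

\begin{prop}\label{tang}
Let $B\in\cT^k$. For $u\in\cF$ we have $Bu\in\cD$ and $\gamma(Bu)=B_\partial\gamma u$. Moreover,
\begin{equation}\label{est}
\|Bu\|_\rho\le Ch^{-k-\rho}\|u\|\qquad\text{for }u\in E_h,\quad -\tfrac12<\rho\le r,
\end{equation}
with $C$ independent of $h$ and $u$.
\end{prop}

Taking $\rho=m/2$, we obtain for $Q\in\Psi^m$ with $-1<m<2r$ that
\begin{equation}\label{form}
|(QBu,v)|\le Ch^{-m-k}\|u\|\,\|v\|,\qquad u,v\in E_h.
\end{equation}
The orders we need are $m=0,\,1,\,2s-1,\,2s$, and all lie in this range.

The next result is a Pohozaev identity for multipliers of arbitrary order.

\begin{prop}\label{iden}
Let $Z$ be any smooth real vector field, $B\in\cT^k$, and $M=ZB$. Then $[L,M]\in\Psi^{2s}\cT^k$, and for $u,v\in\cF$
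\begin{equation}\label{id}
(Mu,Av)-(MAu,v)=([L,M]u,v)+\int_\dO(Z\cdot N)\,(B_\partial\gamma u)\,\overline{\gamma v}.
\end{equation}
For $M=B$ the same formula holds without the boundary term.
\end{prop}

Passing to the limit in \eqref{id} leads to a transport equation, which is solved by the following lemma.

\begin{lem}\label{super}
Let $\mu=\mu_t\,dt$, where $\mu_t$, $t\in\R$, are probability measures on $\overline\Omega\times S^{n-1}$. Let $\omega$ be a nonnegative Radon measure on $\R\times\dO\times\{|\xi|\le1\}$. Assume that
\begin{equation}\label{transp}
\int(\partial_ta+\xi\cdot\nabla_xa)\,d\mu+\int N\cdot\nabla_\xi a\,d\omega=0\qquad\text{for all }a\in C^1_c(\R^{1+2n}).
\end{equation}
Then for each compact interval $I$ there is a probability measure $\Pi$ on the rays on $I$ such that, over the interior of $I$,
\[
\int a\,d\mu=\iint a(t,x(t),\dot x(t))\,dt\,d\Pi,\qquad \int\psi(t,x)\,d\omega=\iint\psi(t,x(t))\,dm_x\,d\Pi .
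\]
\end{lem}

Burq, Dehman and Le Rousseau \cite{BDL} proved, for $C^1$ metrics, that the support of a solution of the G\'erard--Leichtnam equation is a union of rays. They asked whether a superposition principle holds. Lemma \ref{super} provides one for the Euclidean metric on bounded time intervals. We derive it from a theorem of Smirnov \cite{Smi}.

\section{Behavior of tangential derivatives near $\dO$}\label{s3}

\begin{proof}[Proof of Lemma \ref{comm}]
The case $k=0$ is clear. By the Leibniz rule and \eqref{incl}, it suffices to consider one tangential field $Y$. The principal symbol of $[L,Y]$ is $2s|\xi|^{2s-2}q_x(\xi)$, where $q_x(\xi)=\sum\xi_i\xi_j\partial_iY_j$. Near $\dO$ we have $Y\cdot N=0$ and $(D^2d)N=0$, so
\begin{equation}\label{qN}
q_x(N)=N\cdot\nabla(Y\cdot N)-Y\cdot(D^2d)N=0.
\end{equation}
Let $N'=\chi N$, where $\chi=1$ near $\dO$ and $\chi$ is supported where \eqref{qN} holds. Put $\xi'=\xi-(N'\cdot\xi)N'$. Then $\xi'_j=Y_j'\cdot\xi$ for tangential fields $Y'_j$. Since $q_x(N')=0$ everywhere, expanding $q_x(\xi'+(N'\cdot\xi)N')$ gives $q_x(\xi)=\sum_j\ell_j(x,\xi)\xi'_j$ with $\ell_j$ linear in $\xi$. Hence $[L,Y]=\sum Q_jY'_j+Q_0$ with $Q_j,Q_0\in\Psi^{2s-1}$.
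\end{proof}

By \eqref{qN}, the divergence of a tangential field coincides on $\dO$ with its surface divergence. In particular $(B^*)_\partial=(B_\partial)^*$.

\begin{proof}[Proof of Proposition \ref{tang}]
\emph{Step 1: regularity.} Let $A\phi=\lambda\phi$. We show by induction that $\cT^k\phi\subset\Ht^r$. For $k=0$ this follows from Theorem \ref{grubb}(i). Assume it for $k$. Let $B$ be a product of $k$ tangential fields, $v=B\phi$, and let $Y$ be tangential with compact support. In $\Omega$ we have $(A-\lambda)v=g:=[L,B]\phi$. By Lemma \ref{comm} and \eqref{incl}, both $g$ and $Yg$ lie in $\Psi^{2s}\cT^k\phi\subset H^{r-2s}_{\rm loc}$.

Let $U_\tau$ be composition with the flow of $Y$, which preserves $\Omega$, and let $L_\tau=U_\tau LU_{-\tau}$. The quotient $v_\tau=(U_\tau v-v)/\tau\in\Ht^r$ satisfies
\[
(A-\lambda)v_\tau=\frac{U_\tau g-g}{\tau}+\frac{L-L_\tau}{\tau}U_\tau v\quad\text{in }\Omega.
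\]
As $\frac{d}{d\tau}L_\tau=U_\tau[Y,L]U_{-\tau}$ has order $2s$, the right hand side is bounded in $H^{r-2s}(\Omega)$. Also $v_\tau$ is bounded in $H^{r-1}$. Theorem \ref{grubb}(i) and interpolation give
\[
\|v_\tau\|_r\le C+C\|v_\tau\|_{r-2s}\le C'+\tfrac12\|v_\tau\|_r.
\]
Thus $Yv\in\Ht^r$, and the induction is complete.

Now for any $B\in\cT^k$, Lemma \ref{comm} gives $[L,B]\phi\in H^{r-2s+1}_{\rm loc}$. Therefore $AB\phi=\lambda B\phi+[L,B]\phi\in H^\sigma(\Omega)$, that is, $B\phi\in\cD$.

\emph{Step 2: traces.} Let $\eta\in C_c^\infty(0,1)$ with $\int t^s\eta(t)\,dt=\Gamma(1+s)$, and let $g$ be smooth. We claim that
\begin{equation}\label{tr}
\int_\dO g\,\gamma v=\lim_{\delta\to0}\delta^{-s-1}\int_\Omega g\,v\,\eta(d/\delta)\qquad\text{for }v\in\cD.
\end{equation}
The limit exists for each of the two summands in Theorem \ref{grubb}(ii). For the first this follows from the trace theorem. For the second it follows from Hardy's inequality $\|w\|_{L^2(\{d<\delta\})}\le C\delta^\rho\|w\|_\rho$, $w\in\Ht^\rho$. By the Banach--Steinhaus theorem the limit is continuous on $\cD$. Since \eqref{tr} holds on the dense subspace $d^sC^\infty(\overline\Omega)$, the claim follows.

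A tangential field $Y$ annihilates $\eta(d/\delta)$ for small $\delta$. So if $v,Yv\in\cD$, integration by parts in \eqref{tr} gives $\gamma(Yv)=Y_\partial\gamma v$. Similarly $\gamma(av)=a\gamma v$ for smooth $a$. Hence $\gamma(Bu)=B_\partial\gamma u$.

\emph{Step 3: the estimate for $\rho=r$.} We use induction on $k$, taking $B=1$ when $k=0$. Let $K=K(h)$ be the best constant in \eqref{est}, which is finite since $\dim E_h<\infty$. Let $u\in E_h$, $\|u\|=1$, and $w=Au\in E_h$. Then $\|w\|\le Ch^{-2s}$, so
\begin{equation}\label{up}
\|Bw\|_{H^r(\Omega)}\le CKh^{-k-r-2s}.
\end{equation}
We also have, with a constant independent of $K$,
\begin{equation}\label{low}
\|Bw\|_{H^{\rho_0}(\Omega)}\le Ch^{-k-\rho_0-2s},\qquad
\rho_0=\begin{cases}-s&\text{if }k=0,\\ r-2s-1&\text{if }k\ge1.\end{cases}
\end{equation}
For $k=0$ this follows from $\|u\|_s\le Ch^{-s}$. For $k\ge1$ it follows from $Bw=BLu$ in $\Omega$, the inclusion $BL\in\Psi^{2s+1}\cT^{k-1}$, and the induction hypothesis.

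Since $\rho_0<r-2s<r$, interpolation between \eqref{up} and \eqref{low} gives $\|Bw\|_{H^{r-2s}(\Omega)}\le CK^\theta h^{-k-r}$ for some $\theta<1$. The commutator $[L,B]$ vanishes if $k=0$, and belongs to $\Psi^{2s}\cT^{k-1}$ otherwise. Applying Theorem \ref{grubb}(i) to $ABu=Bw+[L,B]u$, we find $K\le C(K^\theta+1)$. Thus $K\le C$.

\emph{Step 4: other values of $\rho$.} Interpolation with $\|Bu\|_{-k}\le C\|u\|$ leaves only the case $k=0$, $-\frac12<\rho<0$. For such $\rho$ the norms of $\Ht^\rho$ and $H^\rho(\Omega)$ are equivalent. Write $u=Av$, where $v\in E_h$ and $\|v\|\le Ch^{2s}\|u\|$. If $\rho\ge-s$, interpolate between $L^2$ and $\|u\|_{H^{-s}(\Omega)}\le C\|v\|_s\le Ch^s\|u\|$. If $\rho<-s$, then $\|u\|_\rho\le C\|v\|_{\rho+2s}$ with $\rho+2s<s$, and finitely many repetitions reduce us to a case already treated.
\end{proof}

\begin{proof}[Proof of Proposition \ref{iden}]
By Lemma \ref{comm}, $[L,M]=[L,Z]B+Z[L,B]\in\Psi^{2s}\cT^k$.

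Theorem \ref{grubb}(i) shows that $\partial_i:\cD\to\Ht^{-\sigma}$ is bounded. So both sides of \eqref{ibp} are continuous on $\cD\times\cD$, and \eqref{ibp} holds there by density. Multiplication by a smooth function $a$ preserves $\cD$, because $[L,a]\in\Psi^{2s-1}$. Apply \eqref{ibp} to the pair $(w,Z_iv)$ and sum over $i$. Since $[L,Z_i]^*=-[L,Z_i]$ and $\sum_i[L,Z_i]\partial_i=[L,Z]$, we get
\[
(Zw,Av)-(Aw,Z^*v)=([L,Z]w,v)+\int_\dO(Z\cdot N)\,\gamma w\,\overline{\gamma v},\qquad w,v\in\cD.
\]
Take $w=Bu$, so that $Aw=BAu+[L,B]u$ in $\Omega$. Here $BAu\in\Ht^r$, $[L,B]u\in H^{r-2s+1}_{\rm loc}$ and $Z^*v\in\Ht^{r-1}$. As $r>\max\{s,\frac12\}$, both pairings with $Z^*v$ are defined on $\R^n$, and
\[
(Aw,Z^*v)=(MAu,v)+(Z[L,B]u,v).
\]
Together with $\gamma w=B_\partial\gamma u$, this gives \eqref{id}.

For $M=B$, note that $Bu,B^*v\in\Ht^s$. Thus $(Bu,Av)=(LBu,v)$ and $(BAu,v)=(Lu,B^*v)=(BLu,v)$.
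\end{proof}

\section{The high frequency limit}\label{s4}

\begin{proof}[Proof of Theorem \ref{pressure}]
For small $h$ we have $u_h(t)\in E_h$ for all $t\in\R$. Below, $\psi=\psi(t)\in C_c^\infty(\R)$. We use standard facts on semiclassical measures from \cite[Chapter 5]{Zw}.

\emph{Step 1: the interior measure.} After extracting a subsequence, there is a nonnegative measure $\mu$ on $\R\times\overline\Omega\times\R^n$ such that
\[
\int\psi\,(a(x,hD)u_h,u_h)\,dt\to\int\psi a\,d\mu\qquad\text{for }a\in C_c^\infty(\R^{2n}).
\]
Let $Q\in\Psi^m$, $-1<m<2r$, and $B\in\cT^k$, with principal symbols $q$ and $b$ of degrees $m$ and $k$. We claim that
\begin{equation}\label{lim}
h^{m+k}\int\psi\,(QBu_h,u_h)\,dt\to\int\psi\,qb\,d\mu.
\end{equation}
We may multiply $Q$ on the left by a cutoff equal to $1$ near $\overline\Omega$. Let $\chi_\delta\in C_c^\infty(\R^n\setminus\{0\};[0,1])$ equal $1$ for $\delta\le|\xi|\le1/\delta$. Using \eqref{est} with $\rho=m/2\pm c$ for a small $c>0$, we get
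\[
\limsup_{h\to0}\ \sup_t\ h^{m/2}\|(1-\chi_\delta(hD))u_h\|_{m/2}\le C\delta^c.
\]
So replacing the second entry in \eqref{lim} by $\chi_\delta(hD)u_h$ costs $O(\delta^c)$ in the limit. After this replacement the limit is $\int\psi\chi_\delta qb\,d\mu$, by the semiclassical calculus. By \eqref{est} and Fatou's lemma, $\psi|\xi|^m(1+|b|^2)$ is integrable over $\{\xi\neq0\}$, so we may let $\delta\to0$. The case $Q=B=1$ shows that $\mu=\mu_t\,dt$, where the $\mu_t$ are probability measures that do not charge $\{\xi=0\}$. This proves \eqref{lim}.

\emph{Step 2: the boundary measure.} On $W(1/h,R_h)$, Taylor's formula gives
\[
A=c_h+2sh^{1-2s}\Lambda+O(h^{2-2s}R_h^2),\qquad c_h\in\R.
\]
Also $(Mu_h,\Lambda u_h)-(M\Lambda u_h,u_h)=-i\frac d{dt}(Mu_h,u_h)$. Let $g_h=h^s\gamma u_h$. Proposition \ref{iden} and \eqref{form} yield, for $B\in\cT^k$ and $M=ZB$,
\begin{align}
-2si\frac d{dt}h^{k}(Bu_h,u_h)&=h^{2s-1+k}([L,B]u_h,u_h)+o(1),\label{evB}\\
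-2si\frac d{dt}h^{k+1}(Mu_h,u_h)&=h^{2s+k}([L,M]u_h,u_h)\notag\\
&\qquad+\int_\dO(Z\cdot N)\,(h^kB_\partial g_h)\,\overline{g_h}+o(1).\label{evM}
\end{align}
The errors are $O(hR_h^2)$, uniformly in $t$.

Take $Z=N$ and $B=B_1^*B_1$ in \eqref{evM}, with $B_1\in\cT^l$, and integrate against $\psi\ge0$. By \eqref{form}, $h^l(B_1)_\partial g_h$ is bounded in $L^2_{\rm loc}(\R;L^2(\dO))$. This holds for every $l$ and $B_1$. Hence a subsequence of $g_h$ has a semiclassical measure $\nu\ge0$ on $\R\times T^*\dO$, with finite moments of all orders locally in $t$, and
\begin{equation}\label{nu}
\int\psi\int_\dO(h^kB_\partial g_h)\,\overline{g_h}\,dt\to\int\psi\,b\,d\nu .
\end{equation}
We identify $T^*\dO$ with $\{(x,\eta):x\in\dO,\ \eta\perp N(x)\}$.

Let $\mathcal S$ be the algebra generated by the smooth functions of $x$ and the symbols $Y\cdot\xi$ of tangential fields. It contains the components of $\xi^T=\xi-(N\cdot\xi)N$, and every polynomial in $\xi$ whose coefficients vanish near $\dO$. Pass to the limit in \eqref{evB} and \eqref{evM}, using \eqref{lim}, \eqref{nu}, and the memberships in Lemma \ref{comm} and Proposition \ref{iden}. For $a=b_0+(Z\cdot\xi)b$ with $b_0,b\in\mathcal S$, we obtain
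\begin{equation}\label{adm}
\int\big(\psi'a+\psi\,|\xi|^{2s-2}\xi\cdot\nabla_xa\big)\,d\mu=-\frac1{2s}\int\psi\,(Z\cdot N)\,b\,d\nu .
\end{equation}

\emph{Step 3: the supports.} Since $(LBu_h,u_h)=(Bu_h,Au_h)$ and $h^{2s}Au_h=u_h+o(1)$ in $L^2$, \eqref{lim} gives
\begin{equation}\label{char}
\int\psi\,(|\xi|^{2s}-1)\,b\,d\mu=0\qquad\text{for }b\in\mathcal S.
\end{equation}
The choice $b=\theta(x)(|\xi|^2-1)$ with $0\le\theta\in C_c^\infty(\Omega)$ shows that $|\xi|=1$ $\mu$-a.e.\ over $\Omega$.

To treat the part of $\mu$ over $\dO$, use \eqref{adm} with $a=\chi(d/\delta)\,d\,(N\cdot\xi)$, where $\chi\in C_c^\infty(\R)$ equals $1$ near $0$. The right hand side vanishes. As $\delta\to0$, we have $|a|\le C\delta|\xi|$, while $\xi\cdot\nabla_xa$ is bounded by $C|\xi|^2$ and converges pointwise to $\chi_\dO\,(N\cdot\xi)^2$. By dominated convergence, $N\cdot\xi=0$ $\mu$-a.e.\ over $\dO$. Now \eqref{char} with $b=|\xi^T|^2-1$ becomes
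\[
\int_{\{x\in\dO\}}\psi\,(|\xi|^{2s}-1)(|\xi|^2-1)\,d\mu=0.
\]
Therefore $|\xi|=1$ $\mu$-a.e.

Next take $a=(N\cdot\xi)|\xi^T|^{2k}$ in \eqref{adm}. Since $|\xi^T|\le1$ on $\supp\mu$, we get $\int\psi|\eta|^{2k}d\nu\le C(1+k)$ for all $k$. Thus $|\eta|\le1$ $\nu$-a.e.

\emph{Step 4: the transport equation.} Define $\omega$ by spreading $\nu/(2s)$ uniformly along the chords of the unit ball parallel to $N$:
\[
\int f\,d\omega=\frac1{2s}\int\Big(\frac12\int_{-1}^1f\big(t,x,\eta+\theta\sqrt{1-|\eta|^2}\,N\big)\,d\theta\Big)\,d\nu(t,x,\eta).
\]
We check \eqref{transp} for test functions $\psi(t)a(x,\xi)$ with $a$ polynomial in $\xi$.

For $a=b_0+(Z\cdot\xi)b$, it is exactly \eqref{adm}, because over $\dO$ the elements of $\mathcal S$ are constant along the chords. For $a=(|\xi|^2-1)c(x,\xi)$, both integrals in \eqref{transp} vanish. Indeed, $a$ vanishes at both ends of each chord, and $N\cdot\nabla_\xi a=0$ when the chord reduces to a point. Every polynomial in $\xi$ with smooth coefficients is a sum of symbols of these two types. This follows from a partition of unity and the relations
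\[
\xi=\xi^T+(N\cdot\xi)N,\qquad (N\cdot\xi)^2=1-|\xi^T|^2+(|\xi|^2-1),
\]
which hold near $\dO$. Both measures have compact support in $(x,\xi)$, so \eqref{transp} follows by polynomial approximation in $C^1$.

By \eqref{lim} and \eqref{nu} with $k=0$, the weak limits of $|u_h|^2$ and $|g_h|^2$ are the $(t,x)$-marginals of $\mu$ and $2s\,\omega$. The theorem now follows from Lemma \ref{super}.
\end{proof}

For Proposition \ref{sharp} we need to prescribe the initial data of the rays.

\begin{lem}\label{packet}
Let $x_0\in\Omega$, $|\xi_0|=1$, and let $0$ be an interior point of $I$. Let $R_h\to\infty$ with $R_h=o(h^{-1/2})$. There are data $u_h^0$ as in Theorem \ref{pressure} for which $\Pi$-a.e.\ ray has $x(0)=x_0$ and $\dot x(0)=\xi_0$.
\end{lem}

\begin{proof}
Let $v_h=c_h\zeta(R_h^{1/2}(x-x_0))e^{i\xi_0\cdot x/h}$, with $\zeta\in C_c^\infty$ and $\|v_h\|=1$. By Plancherel's theorem, $\|(h^{2s}A-1)v_h\|\le ChR_h^{1/2}$. On the other hand $|(h\kappa)^{2s}-1|\ge chR_h$ when $|\kappa-1/h|>R_h$. So the normalized projection $u_h^0$ of $v_h$ on $W(1/h,R_h)$ satisfies $\|u_h^0-v_h\|\to0$.

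Let $B=\theta$ or $B=-i\theta\partial_j$ with $\theta\in C_c^\infty(\Omega)$, of order $k$ and symbol $b$. Using \eqref{est}, we find $h^k(Bu_h^0,u_h^0)\to b(x_0,\xi_0)$. By \eqref{evB} and \eqref{form}, the functions $t\mapsto h^k(Bu_h,u_h)$ are uniformly Lipschitz. By \eqref{lim} and Lemma \ref{super}, their limit is $\int b(x(t),\dot x(t))\,d\Pi$, which is continuous in $t$ because rays are straight in $\Omega$. At $t=0$ this gives $x(0)=x_0$ a.e.\ and $\int\dot x(0)\,d\Pi=\xi_0$. These are unit vectors, so $\dot x(0)=\xi_0$ a.e.
\end{proof}

\section{Case I: the wave and Schr\"odinger equations}\label{s5}

Let $\cC u=(\gamma\Lambda^{-s}u)|_\Sigma\in L^2(\Sigma)$ for $u\in\cF$. We start with an upper bound. Take $M=N\cdot\nabla$ and $v=u\in W(1/h,1)$ in \eqref{id}, and replace $A$ by $A-h^{-2s}$ on the left hand side, which does not change it. By \eqref{form}, $\|\gamma u\|_{L^2(\dO)}^2\le Ch^{-2s}\|u\|^2$ for small $h$. Thus $\cC$ is bounded on $W(\kappa,1)$ uniformly in $\kappa$.

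For $\alpha\ge1$, an interval of length one in the spectrum of $\Lambda^\alpha$ corresponds to an interval of bounded length in that of $\Lambda$. Summing over such intervals with the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{admis}
\|\cC u\|\le C\|\langle\Lambda^\alpha-\tau\rangle u\|\qquad\text{for }u\in\cF,\ \tau\in\R,
\end{equation}
where $\langle z\rangle=(1+z^2)^{1/2}$.

The next lemma passes from spectral windows to all data. It combines a frequency localization, in the spirit of \cite{Leb,BZ}, with Haraux's method for adding low frequencies \cite{Har}.

\begin{lem}\label{abstract}
Let $H$ be self-adjoint with compact resolvent. Let $\cC$ be a linear map from the span of its eigenvectors to a Hilbert space, which annihilates no eigenvector and satisfies $\|\cC u\|\le C\|\langle H-\tau\rangle u\|$ for all $\tau\in\R$. Suppose there are $\chi\in C_c^\infty(0,T)$ and $c>0$ with the following property: for every $R$ there is $\tau_R$ such that
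\[
\|\chi\,\cC e^{-itH}u\|_{L^2_t}\ge c\|u\|
\]
whenever $u$ has spectrum in $[\tau-R,\tau+R]$ with $|\tau|\ge\tau_R$. Then
\[
\|\cC e^{-itH}u\|_{L^2(0,T)}\asymp\|u\|
\]
on the span of the eigenvectors.
\end{lem}

\begin{proof}
By Plancherel's theorem,
\[
2\pi\|\chi\,\cC e^{-itH}u\|^2_{L^2_t}=\int\|\cC\,\widehat\chi(H-\tau)u\|^2d\tau.
\]
The right hand side is at most $C\|u\|^2\int\langle z\rangle^2|\widehat\chi(z)|^2dz$. This is true for any cutoff $\chi$, and gives the upper bound.

Let $\psi\in C_c^\infty(-1,1)$ be real with $\int\psi^2=1$, and let $\psi_\zeta(\tau)=R^{-1/2}\psi((\tau-\zeta)/R)$. Then
\[
\int\psi_\zeta(\tau)^2d\zeta=1,\qquad \int|\psi_\zeta(\tau)-\psi_\zeta(\tau')|^2d\zeta\le CR^{-2}|\tau-\tau'|^2.
\]
The second bound and the hypothesis on $\cC$ give
\[
\iint\big\|\cC\,\widehat\chi(H-\tau)\big(\psi_\zeta(\tau)-\psi_\zeta(H)\big)u\big\|^2d\tau\,d\zeta\le CR^{-2}\|u\|^2.
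\]
If $u$ has spectrum in $\{|\tau|\ge\tau_R+R\}$, it follows that
\[
\|\chi\,\cC e^{-itH}u\|_{L^2_t}\ge\Big(\int\|\chi\,\cC e^{-itH}\psi_\zeta(H)u\|_{L^2_t}^2d\zeta\Big)^{1/2}-\frac CR\|u\|\ge\Big(c-\frac CR\Big)\|u\|.
\]
Fix $R$ so that the last constant is positive.

Let $\tau_1,\dots,\tau_J$ be the remaining eigenvalues, and write $u=u_{\rm lo}+u_{\rm hi}$ accordingly. Choose $\delta>0$ with $\supp\chi\subset(\delta,T-\delta)$, and let
\[
f(z)=\prod_{j=1}^J\Big(1-\frac{\sin(\delta(z-\tau_j)/J)}{\delta(z-\tau_j)/J}\Big).
\]
This function vanishes at each $\tau_j$ and is bounded below on the rest of the spectrum. It is the Fourier transform of a finite measure supported in $[-\delta,\delta]$, so $\cC e^{-itH}f(H)u$ is a convolution in time of $\cC e^{-itH}u$ with such a measure. Applying the previous estimate to $f(H)u$, we get $\|u_{\rm hi}\|\le C\|\cC e^{-itH}u\|_{L^2(0,T)}$.

By the upper bound, $\|\cC e^{-itH}u_{\rm lo}\|_{L^2(0,T)}$ satisfies the same inequality. This quantity is a norm on the finite dimensional space of the $u_{\rm lo}$, since distinct exponentials are linearly independent and $\cC$ annihilates no eigenvector. The lower bound follows.
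\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(a)} and {\rm(b)}]
We first show that the set of rays on $[0,T_0]$ is compact for uniform convergence. From $\frac d{dt}(N(x)\cdot\dot x)=m_x+D^2d(\dot x,\dot x)$ we see that the masses of the $m_x$ are uniformly bounded. So the velocities are bounded in $BV$, and along a subsequence they converge in $L^1$ while the impulses converge weakly. The limit is a ray.

The same argument shows that $x\mapsto\int\chi(t)^2\theta(x(t))\,dm_x$ is continuous for $\chi\in C_c^\infty(0,T_0)$ and $\theta\in C_c(\Sigma)$. Let $\chi$ and $\theta$ increase to $1$. By compactness and the geometric control condition, there are $\chi,\theta$ with values in $[0,1]$ and $c_0>0$ such that
\[
\int\chi(t)^2\theta(x(t))\,dm_x\ge c_0\qquad\text{for every ray.}
\]
We claim that for every $R$, once $\kappa$ is large enough,
\begin{equation}\label{window}
\int\chi^2\|\cC e^{-it\Lambda}u\|^2dt\ge sc_0\|u\|^2\qquad\text{for }u\in W(\kappa,R).
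\end{equation}
Otherwise we would have counterexamples $u$ with $\kappa=1/h\to\infty$. Theorem \ref{pressure}, applied to $\Lambda^{-s}u/\|\Lambda^{-s}u\|$, shows that the lower limit of their quotients is at least $2sc_0$, a contradiction.

If $u\in W(\kappa,\delta)$ with $\delta\le1$, then $\|\cC(e^{-it\Lambda}-e^{-it\kappa})u\|\le C\delta|t|\,\|u\|$ by \eqref{admis}. So \eqref{window} gives $\delta,c>0$ such that
\begin{equation}\label{cluster}
\|\cC u\|\ge c\|u\|\qquad\text{for }u\in W(\kappa,\delta)\text{ and }\kappa\text{ large}.
\end{equation}
In particular $\dim\cN_\Sigma<\infty$. The space $\cN_\Sigma^\perp$ is invariant under $A$, and $\cC$ annihilates no eigenfunction in it. We apply Lemma \ref{abstract} on this space.

For $H=\Lambda$, the hypotheses are \eqref{admis} and \eqref{window}. Thus, for every $s>0$ and $T\ge T_0$,
\begin{equation}\label{half}
\|\cC e^{-it\Lambda}u\|_{L^2(0,T)}\asymp\|u\|\qquad\text{for }u\in\cF\cap\cN_\Sigma^\perp.
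\end{equation}
For $H=\Lambda^\alpha$ with $\alpha>1$, a spectral window of fixed length for $H$ at high frequency lies in some $W(\kappa,\delta)$. So \eqref{cluster}, applied to $e^{-itH}u$ for each $t$, gives the hypothesis for any nonzero $\chi$ and any $T>0$. Taking $\alpha=2s$ and the datum $\Lambda^su(0)$, we obtain (b).

For (a), write
\[
u=\Lambda^{-s}\big(e^{-it\Lambda^s}u^++e^{it\Lambda^s}u^-\big),
\]
so that the energy is comparable to $\|u^+\|^2+\|u^-\|^2$. Apply Lemma \ref{abstract} to $H=\operatorname{diag}(\Lambda^s,-\Lambda^s)$ and the map $(u^+,u^-)\mapsto\cC u^++\cC u^-$. Each eigenvector, and each window at high frequency, involves only one component. So the hypotheses follow again from \eqref{admis} and \eqref{cluster}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
For (ii), note that $A=\Lambda$. Use Lemma \ref{packet} with $(x_0,\xi_0)=(x(0),\dot x(0))$. Then $\Pi$ is the Dirac mass at $x$, and Theorem \ref{pressure} gives $h^{2s}\int_0^T\int_\Sigma|\gamma u_h|^2\to0$. But $h^s\|u_h^0\|_{s}\asymp1$.

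In (i), the lower bound would give $\|u\|\le C\|\cC e^{-it\Lambda^\alpha}u\|_{L^2(0,T)}$ for some $\alpha<1$. For fixed $R$, the operator $e^{-it\Lambda^\alpha}-e^{-it\kappa^\alpha}$ tends to zero on $W(\kappa,R)$ as $\kappa\to\infty$. By \eqref{admis} with exponent $1$, we would get $\kappa^{-s}\|\gamma u\|\ge c\|u\|$ on $W(\kappa,R)$ for large $\kappa$, with $c$ independent of $R$. The same would hold on $W(1/h,R_h)$ for some slowly increasing $R_h\to\infty$.

The solutions of Lemma \ref{packet} would then satisfy $h^s\|\gamma u_h(t)\|\ge c$ for all $t$. This contradicts Theorem \ref{pressure}, since their rays do not reach $\dO$ for small $|t|$.
\end{proof}

\section{Case II: the heat equation}\label{s6}

From \eqref{half} and the formula
\[
e^{it\kappa}e^{-it\Lambda}u=u-i\int_0^te^{it'\kappa}e^{-it'\Lambda}(\Lambda-\kappa)u\,dt',
\]
we obtain the resolvent estimate
\begin{equation}\label{res}
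\|u\|\le C\|(\Lambda-\kappa)u\|+C\|\cC u\|,\qquad u\in\cF\cap\cN_\Sigma^\perp,\ \kappa\in\R.
\end{equation}
The lack of such boundary estimates is pointed out in \cite{BWZ}. That they lead to null controllability is a known principle \cite{DM}. We give a direct argument, which ends with Miller's form \cite{Mil} of the Lebeau--Robbiano iteration.

In this section $s>1/2$ and $a=\max\{\frac1{2s},\frac12\}<1$.

\begin{lem}\label{spec}
For each $\lambda\ge1$ there is an integer $\ell\le C\lambda^a$ such that
\[
\|v\|^2\le e^{C\lambda^a}\sum_{j=0}^\ell\|\cC e^{-jA/\lambda}v\|^2
\]
for every $v\in\cN_\Sigma^\perp$ which is a combination of eigenfunctions with eigenvalues at most $\lambda$.
\end{lem}

\begin{proof}
Let $K=\lambda^{1/(2s)}$, and parametrize $\kappa\in[0,K]$ by $\theta\in[0,\pi]$ through
\[
y:=e^{-\kappa^{2s}/\lambda}=\tfrac12(1+e^{-1})+\tfrac12(1-e^{-1})\cos\theta.
\]
The function $\sqrt{\log(1/y)}$ is Lipschitz in $\theta$. Hence $|\kappa(\theta)-\kappa(\theta_0)|\le CK|\theta-\theta_0|^b$, where $b=\min\{1,1/s\}$.

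Let $F_\ell\ge0$ be the Fej\'er kernel of degree $\ell$, and let $q_{\theta_0}(\theta)=F_\ell(\theta-\theta_0)+F_\ell(\theta+\theta_0)$. This is a polynomial in $y$ of degree at most $\ell$, bounded by $2(\ell+1)$ on $[e^{-1},1]$. So its coefficients are bounded by $C^\ell$. For $\theta,\theta_0\in[0,\pi]$ we have $q_{\theta_0}(\theta)\le C\min\{\ell,\ell^{-1}|\theta-\theta_0|^{-2}\}$, and therefore
\[
\int_0^\pi q_{\theta_0}(\theta)^2|\theta-\theta_0|^{2b}d\theta_0\le C\ell^{1-2b},\qquad\text{while}\qquad\int_0^\pi q_{\theta_0}(\theta)^2d\theta_0\ge c\ell.
\]
Apply \eqref{res} to $q_{\theta_0}(\theta(\Lambda))v$ with $\kappa=\kappa(\theta_0)$. Squaring and integrating in $\theta_0$, we get
\[
c\ell\|v\|^2\le CK^2\ell^{1-2b}\|v\|^2+C^\ell\sum_{j=0}^\ell\|\cC e^{-jA/\lambda}v\|^2.
\]
It suffices to take for $\ell$ a large multiple of $K^{1/b}=\lambda^a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(c)}]
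We may assume $T\le1$. Let $z=\Lambda^su$, so that $\cC z=\gamma u|_\Sigma$. Given $0<\tau\le1$ and a large constant $M$, define $\lambda$ by $\lambda\tau=M\lambda^a$. Then $\lambda^a=(M/\tau)^\beta$ with $\beta=a/(1-a)$, and $\ell/\lambda\le C\tau/M\le\tau/4$.

Split $z=z_{\rm lo}+z_{\rm hi}$ at the eigenvalue $\lambda$. Applying Lemma \ref{spec} to $z_{\rm lo}(t)$ and averaging over $t\in(\tau/2,3\tau/4)$, we find
\[
\|z_{\rm lo}(\tau)\|^2\le\tau^{-1}e^{C\lambda^a}\int_{\tau/2}^\tau\|\cC z_{\rm lo}\|^2dt.
\]
For $t\ge\tau/2$, \eqref{admis} gives
\[
\|z_{\rm hi}(t)\|+\|\cC z_{\rm hi}(t)\|\le C\|\Lambda z_{\rm hi}(t)\|\le C\tau^{-1}e^{-\lambda\tau/4}\|z(0)\|.
\]
Since $\tau^{-1}\le\lambda$, there is $C_1$, independent of $M$ and $\tau$, such that
\[
\|z(\tau)\|^2\le e^{C_1\lambda^a}\int_0^\tau\|\cC z\|^2dt+e^{(C_1-M/2)\lambda^a}\|z(0)\|^2.
\]
Fix $M\ge2^{\beta+1}C_1$, and let $f(\tau)=e^{-C_1(M/\tau)^\beta}$. After a translation in time, the last inequality implies
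\[
f(\tau)\|z(2\tau)\|^2-f(\tau/2)\|z(\tau)\|^2\le\int_\tau^{2\tau}\|\cC z\|^2dt.
\]
Summing over $\tau=2^{-j}T$, $j\ge1$, we obtain $f(T/2)\|z(T)\|^2\le\int_0^T\|\cC z\|^2dt$. Finally, $\|u(T)\|\le C\|z(T)\|$.
\end{proof}

\section{Generic domains}\label{s7}

For $\Phi\in\cO$, let $U_\Phi v=|\det D\Phi|^{1/2}\,v\circ\Phi$. This is a unitary map which carries the form domain of $\Phi(\Omega)$ onto $\Ht^s$. By the change of variables formula for pseudodifferential operators, if $P\in\Psi^{2s}$ then $U_\Phi PU_\Phi^{-1}$ depends smoothly on $\Phi$ as a bounded form on $\Ht^s$. Taking $P=L$, we see that the eigenvalues are continuous in $\Phi$. So are the simple eigenfunctions, pulled back to $\Ht^s$ and taken up to sign.

Let $Z\in C_c^\infty(B_0;\R^n)$ and $\mathsf Z=Z\cdot\nabla+\frac12\dv Z$. When the domain is moved by the flow $e^{\tau Z}$, the derivative at $\tau=0$ of the pulled back operator is $[\mathsf Z,L]$. If $\phi,\psi$ belong to the same eigenspace, Proposition \ref{iden} gives
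\begin{equation}\label{had}
([\mathsf Z,L]\phi,\psi)=\int_\dO(Z\cdot N)\,\gamma\phi\,\overline{\gamma\psi}.
\end{equation}
By first order perturbation theory, the eigenvalues of this form on the eigenspace are the first order variations of the eigenvalue. This is Hadamard's formula; compare \cite{DFW} for $s<1$.

\begin{proof}[Proof of Theorem \ref{generic}]
Let $\cO_j$ be the open set of $\Phi$ for which $\lambda_1<\dots<\lambda_{j+1}$. Suppose that an eigenspace contains two real orthonormal functions $\phi,\psi$, and that \eqref{had} is a multiple of the identity on it for every $Z$. Then $\gamma\phi\,\gamma\psi=0$ and $(\gamma\phi)^2=(\gamma\psi)^2$. So $\gamma\phi=0$, contrary to \eqref{poho}. Thus every multiple eigenvalue is split by arbitrarily small deformations. Finitely many such steps show that $\cO_j$ is dense.

Let $\{\Sigma_l\}$ be a countable base of nonempty open subsets of $\dO$. Let $\cO_{j,l}$ be the set of $\Phi\in\cO_j$ for which $\gamma\phi_j\not\equiv0$ on $\Phi(\Sigma_l)$. It suffices to show that $\cO_{j,l}$ is open and dense.

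A map $\Phi\in\cO_j$ belongs to $\cO_{j,l}$ if and only if $([\mathsf Z,L]\phi_j,\phi_j)\neq0$ for some $Z$ whose support does not meet $\Phi(\dO\setminus\Sigma_l)$. For fixed $Z$ both conditions are open in $\Phi$. So $\cO_{j,l}$ is open.

For density, let $\Phi\in\cO_j$ and $\Omega_0=\Phi(\Omega)$. Let $Z=\theta N$, where $N$ is the normal field of $\Omega_0$, and $\theta\ge0$ is positive at a point of $\Phi(\Sigma_l)$ and supported in a small neighborhood of it. For $\tau>0$, the domain $\Omega_\tau=e^{\tau Z}(\Omega_0)$ is contained in $\Omega_0$ and misses an open subset of it. Suppose that $e^{\tau Z}\circ\Phi\notin\cO_{j,l}$ for all small $\tau\ge0$. By \eqref{had}, the function $\tau\mapsto\lambda_j(\Omega_\tau)$ has zero derivative. Hence $\lambda_j(\Omega_\tau)=\lambda_j(\Omega_0)=:\lambda$ for some $\tau>0$.

In the span of the first $j$ eigenfunctions of $\Omega_\tau$, choose $w\neq0$ orthogonal to the first $j-1$ eigenfunctions of $\Omega_0$. Its Rayleigh quotient is both at most and at least $\lambda$, so $w$ is an eigenfunction of $\Omega_0$. But $w$ vanishes on an open subset of $\Omega_0$, and therefore so does $Lw$. If $s$ is not an integer, a function in $H^s(\R^n)$ which vanishes on an open set together with $Lw$ is identically zero \cite{CMR}. If $s$ is an integer, $w$ is real analytic in the connected set $\Omega_0$. In both cases $w\equiv0$, a contradiction.
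\end{proof}

\begin{proof}[Proof of Corollary \ref{exact}]
In case (i), $\cN_\Sigma=\{0\}$ by Theorem \ref{generic}. In case (ii), $\cN_\Sigma=\{0\}$ by \eqref{poho}, which is \eqref{id} with $Z=x-x_0$ and $B=1$. If a ray on $[0,T_0]$ received no impulse from $\Sigma$, we would have
\[
\frac d{dt}\big((x-x_0)\cdot\dot x\big)=1+(x-x_0)\cdot N(x)\,m_x\ge1,
\]
and so $T_0\le2\max_{\overline\Omega}|x-x_0|$. Hence the geometric control condition holds.
\end{proof}

\appendix
\section{Proof of Lemma \ref{super}}

We use Smirnov's decomposition \cite[Theorem C]{Smi}. Let $J$ be a finite vector measure on a Euclidean space whose divergence is a finite measure. Then there are a divergence free measure $J_0$ and a measure $\Pi'$ on simple oriented curves $c$ of finite length such that
\[
J=J_0+\int[c]\,d\Pi',\qquad |J|=|J_0|+\int|[c]|\,d\Pi',\qquad |\dv J|=\int|\dv[c]|\,d\Pi'.
\]
Here $[c]$ is the unit tangent of $c$ times arclength measure.

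\begin{proof}[Proof of Lemma \ref{super}]
Let $(t_0,t_1)\supset I$, and let $J$ be the restriction to $\{t_0<t<t_1\}$ of the measure
\[
(1,\xi,0)\,\mu+(0,0,N(x))\,\omega\qquad\text{on }\R_t\times\R^n_x\times\R^n_\xi.
\]
By \eqref{transp}, for almost every choice of $t_0,t_1$ we have $\dv J=\delta_{t_0}\otimes\mu_{t_0}-\delta_{t_1}\otimes\mu_{t_1}$. Apply Smirnov's theorem. The third identity shows that $\Pi'$ is a probability measure, and that almost every curve goes from $\{t=t_0\}$ to $\{t=t_1\}$.

Write $\mu=\alpha|J|$ and $\omega=\beta|J|$ on this strip, with Borel functions $\alpha,\beta\ge0$. We may assume that $\alpha=0$ unless $|\xi|=1$, and that $\beta=0$ unless $x\in\dO$. Then $J=V|J|$ with
\[
V=(\alpha,\ \alpha\xi,\ \beta N(x)).
\]
The second identity says that there is no cancellation. Hence $J_0=V|J_0|$, and almost every curve lies in $\supp J$ and has unit tangent $V$ almost everywhere. Testing $\dv J_0=0$ with the function $t$ gives $\int\alpha\,d|J_0|=0$. Testing next with $N(x)\cdot\xi$ gives $\int\beta\,d|J_0|=0$. So $J_0=0$.

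Along almost every curve, parametrized by arclength $\ell$,
\[
t'=\alpha,\qquad x'=\alpha\xi,\qquad \xi'=\beta N(x).
\]
Thus $x$ is a Lipschitz function of $t$ with values in $\overline\Omega$, and $\dot x=\xi$ is a unit vector for almost every $t$. Let $m$ be the image of $\beta\,d\ell$ under $\ell\mapsto t(\ell)$. It is a finite measure concentrated on $\{x(t)\in\dO\}$. For $\varphi\in C_c^\infty(t_0,t_1)$,
\[
\int\dot\varphi\,\dot x\,dt=\int\xi\,\frac{d}{d\ell}\varphi(t(\ell))\,d\ell=-\int\varphi\,N(x)\,dm.
\]
Therefore $x$ is a ray with impulse $m$.

Finally, multiply $|J|=\int|[c]|\,d\Pi'$ by $\alpha$ and by $\beta$. The images of $\alpha\,d\ell$ and $\beta\,d\ell$ under $t(\ell)$ are $dt$ and $m$. This gives the two formulas of the lemma, with $\Pi$ the image of $\Pi'$ under $c\mapsto x|_I$.
\end{proof}

\end{document}
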